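\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\def\RR{\mathbb{R}}
\def\BB{\mathbb{B}}
\def\EE{\mathbb{E}}
\def\CC{\mathcal{C}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The shape of convex hulls in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, to leading order, the closed convex hull of three nearby points in any Riemannian manifold. It is a lens whose profile is given explicitly by two solutions of the one-dimensional heat equation. In dimension three we obtain a closed formula for the leading term of its volume. For general small sets we prove a ball--box theorem, with exponents read from the curvature tensor and its derivatives. We also answer the local form of a question of Lytchak and Petrunin: points of rank at most one in a closed convex hull lie on geodesics between the generating points. In dimension three, the rest of the boundary is $C^{1,1}$.
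\end{abstract}

\section{Introduction}

We call a set in a Riemannian manifold \emph{convex} if it contains all minimizing geodesics between its points. The smallest convex set containing $Q$ is denoted by $\conv Q$, and its closure is the \emph{closed convex hull}. Marcel~Berger~\cite[Note~6.1.3.1]{Berger} asked what the convex hull of three points is in dimension at least three. Alexander~Lytchak and Anton~Petrunin~\cite{LP} proved that, for a generic metric, the hull of three nearby points not on a geodesic is full-dimensional and is not closed. They also proved that the boundary of a convex set then contains at most countably many maximal geodesics. Hongda~Qiu~\cite{Qiu} constructed convex bodies with a boundary geodesic in every manifold of dimension three or four.

These results do not describe the hull itself. We compute its asymptotic shape and size for nearby points, and we locate its edges at every scale. Manifolds are assumed smooth, connected and complete; completeness plays no role in the local statements.

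Fix $p\in M^n$, $n\geq3$, and independent vectors $v_1,v_2\in T_pM$. Let $\sigma$ be their span, with orthonormal basis $e_1,e_2$, and let $\Delta\subset\sigma$ be the triangle with vertices $0,v_1,v_2$ and area $S$. A vector $\nu\in\sigma^\perp$ defines a linear function on $\sigma$,
\[
\ell(\xi)=\langle R(e_1,e_2)\nu,\xi\rangle .
\]
If $\ell\neq0$, choose affine coordinates $(x,y)$ on $\sigma$ such that $x-\ell$ is constant and the vertices are $(-a,0)$, $(0,1)$, $(b,0)$, with $a,b\geq0$. Then
\[
\Delta=\{-a\leq x\leq b,\ 0\leq y\leq\varphi(x)\}
\]
for a piecewise linear function $\varphi$. The area form of $(e_1,e_2)$ is $\mu\,dx\wedge dy$, where $|\mu|=2S/(a+b)$. Let $y_0$ be the value of $y$ at $0\in\sigma$. Let $P$ be the polynomial that vanishes at the vertices and differs from $\frac16\ell^2(y+2y_0)$ by an affine function.

Let $w^\pm(x,s)$ solve the heat equation $w_s=w_{xx}$ with initial value $\varphi$, where $w^+$ is held at zero at $x=-a,b$, and $w^-$ is held at zero at $x=-a,0,b$. Both are given by the usual sine series. Put
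\begin{equation}
\label{eq:U}
U^+=\int_0^\infty\min\{y,\,w^+(x,s)\}\,ds-\frac{ab}{3}\,y,
\qquad
U^-=\int_0^\infty\max\{0,\,y-\varphi(x)+w^-(x,s)\}\,ds .
\end{equation}

\begin{theorem}
\label{thm:three}
Let $\CC_\epsilon$ be the closed convex hull of $p$, $\exp_p(\epsilon v_1)$, $\exp_p(\epsilon v_2)$. Let $\Lambda_\epsilon$ multiply $\sigma$ by $\epsilon$ and $\sigma^\perp$ by $\epsilon^3$. Then $\Lambda_\epsilon^{-1}\exp_p^{-1}\CC_\epsilon$ is within Hausdorff distance $O(\epsilon)$ of a compact set
\[
\widehat C=\{\xi+z:\ \xi\in\Delta,\ z\in K_\xi\},
\]
and $\vol\CC_\epsilon=(\vol\widehat C+o(1))\,\epsilon^{3n-4}$. The fibers $K_\xi\subset\sigma^\perp$ are convex and are determined as follows. For every $\nu\in\sigma^\perp$, the values of $\langle z,\nu\rangle$ on $K_\xi$ fill the interval with endpoints
\[
\mu\,(P+U^-)(\xi)\qquad\text{and}\qquad\mu\,(P+U^+)(\xi)
\]
if $\ell\neq0$, and they vanish if $\ell=0$.
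\end{theorem}

Define $\mathcal N:\sigma\to\sigma^\perp$ by $\mathcal N\xi=(R(e_1,e_2)\xi)^\perp$.

\begin{corollary}
\label{cor:volume}
If $n=3$, $|\nu|=1$ and $\ell\neq0$, then
\[
\vol\CC_\epsilon=\frac{2a^2+3ab+2b^2}{45\,(a+b)}\,S^2\epsilon^5+o(\epsilon^5).
\]
If $n=4$, then $\vol\CC_\epsilon=\kappa\,|\det\mathcal N|\,S^4\epsilon^8+o(\epsilon^8)$ for an absolute constant $\kappa>0$.
\end{corollary}

\begin{proof}
For $n=3$, multiply the volume in Proposition~\ref{prop:model} by $\mu^2$. For $n=4$, the set $\widehat C$ is the closed hull of the vertices for the geodesics~\eqref{eq:limit}. Hence it is the image under $\operatorname{Id}\oplus\mathcal N$ of the corresponding hull in $\sigma\oplus\sigma$, with $\mathcal N$ replaced by $\operatorname{Id}$. Every $g\in GL(\sigma)$ extends to the symmetry $g\oplus(\det g)g$ of that system, with Jacobian $(\det g)^4$. This gives the formula. Positivity of $\kappa$ follows from Theorem~\ref{thm:box} applied to any example with $\det\mathcal N\neq0$.
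\end{proof}

In dimension three, $a$, $b$ and $a+b$ are the values of $|\mathrm{Ric}(\nu,\nu\times v)|$ on the three sides $v$ of $\Delta$. In $\mathbb{CP}^2$ with curvature in $[1,4]$, a plane of K\"ahler angle $\alpha$ has $|\det\mathcal N|=9\cos^2\alpha\sin^2\alpha$.

The fibers $K_\xi$ lie in the image of $\mathcal N$, so for $n\geq5$ the hull is thinner in the remaining directions. The next theorem finds all of its scales. Let $A\subset T_pM$ be compact and contain $0$. Put $F_0=0$ and $F_1=\operatorname{span}A$. For $j\geq2$, let $F_j$ be spanned by $F_{j-1}$ and the vectors
\[
(\nabla^kR)(u_1,\ldots,u_{k+3}),\qquad k\geq0,\quad u_i\in F_{j_i},\quad j_i\geq1,\quad j_1+\cdots+j_{k+3}\leq j .
\]
Let $E_j=F_j\cap F_{j-1}^\perp$, and let $\Lambda_\epsilon$ now multiply $E_j$ by $\epsilon^j$.

\begin{theorem}
\label{thm:box}
Let $\CC_\epsilon$ be the closed convex hull of $\exp_p(\epsilon A)$.
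\begin{enumerate}
\item If $F_j=T_pM$ for some $j$, then $\Lambda_\epsilon^{-1}\exp_p^{-1}\CC_\epsilon$ is within Hausdorff distance $O(\epsilon)$ of a compact set $\widehat C$. For small $\epsilon$ these sets and $\widehat C$ contain a common ball, and
\[
\vol\CC_\epsilon=(\vol\widehat C+o(1))\,\epsilon^{d},\qquad d=\sum_jj\dim E_j .
\]
\item Otherwise $\vol\CC_\epsilon=O(\epsilon^k)$ for every $k$.
\end{enumerate}
\end{theorem}

The space $\bigcup_jF_j$ is invariant under the Jacobi operators of all orders of its own vectors. By~\cite[Claim~3.1]{LP}, a generic metric has no such subspace of dimension strictly between $1$ and $n$. For these metrics the first case holds whenever $\dim F_1\geq2$.

Theorems~\ref{thm:three} and~\ref{thm:box} are asymptotic. Our last theorem concerns the closed convex hull $\CC$ of an arbitrary closed set $Q$. The \emph{rank} of $p\in\CC$ is the largest dimension of a linear subspace of the tangent cone of $\CC$ at $p$. Lytchak and Petrunin~\cite[Question~B.2]{LP} asked whether all points of rank at most one lie on minimizing geodesics between points of $Q$. Vorobeva and Lebedeva~\cite{VL} gave a counterexample on a flat torus, in which such points fill a closed geodesic. We show that long geodesics are the only obstruction. Define the \emph{skeleton} $\mathcal S$ as the union of $Q$ and all finite, half-infinite or infinite geodesics in $\CC$ whose endpoints, if any, lie in $Q$.

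\begin{theorem}
\label{thm:disc}
Let $p\in\CC\setminus\mathcal S$, and fix a chart about $p$. There is $c>0$ such that, for every $x\in\CC$ near $p$, some map $f$ from the unit disc of $\RR^2$ to $\CC$ satisfies
\[
f(0)=x,\qquad\|f\|_{C^{1,1}}\leq1/c,\qquad|df_0(v)|\geq c|v|\quad(v\in\RR^2).
\]
In particular, every point of rank at most one lies in $\mathcal S$.
\end{theorem}

\begin{corollary}
\label{cor:regular}
Let $Q$ be a compact subset of a Cartan--Hadamard manifold, or of a sufficiently small ball in any Riemannian manifold.
\begin{enumerate}
\item The skeleton is the union of the minimizing geodesics between points of $Q$. Hence Question~B.2 of~\cite{LP} has an affirmative answer for $Q$, in every dimension.
\item If $n=3$ and $\CC$ has interior points, then $\partial\CC\setminus\mathcal S$ is locally a $C^{1,1}$ surface.
\end{enumerate}
\end{corollary}

\begin{proof}
Here $\CC$ is compact and convex, and all geodesics in it are minimizing. This gives the first statement. For the second, $\CC$ is locally the epigraph of a Lipschitz semiconvex function $h$ in a chart~\cite[Lemma~6.2]{GS}. A disc from Theorem~\ref{thm:disc} centered on the graph lies above it, so the slope of its tangent plane is at most $\operatorname{Lip}h$. By the inverse function theorem, $h$ is touched from above at each nearby point by a function with uniformly bounded $C^{1,1}$ norm on a disc of uniform size. Thus $h$ is also semiconcave, and therefore $C^{1,1}$.
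\end{proof}

The closest earlier result is due to Borb\'ely~\cite{Borbely}, who obtained $C^1$ regularity off the skeleton in Cartan--Hadamard three-manifolds. A Euclidean simplex shows that the second statement fails for $n\geq4$. We do not settle the generic case.

\textbf{Open Problem.} In Corollary~\ref{cor:regular}, suppose that $n\geq4$ and the metric is generic. Is $\partial\CC\setminus\mathcal S$ a $C^1$ hypersurface?

Several ideas below are borrowed. Geodesic trees are discrete manifold-valued martingales. For their relation to convexity, and for third-order upper bounds on convex barycenters, see \'Emery--Mokobodzki~\cite{EM} and Arnaudon~\cite{A95}. Continuous martingales were differentiated with respect to the terminal value and the probability measure in~\cite{A97,ALT}. The weighted blow-up imitates the nilpotent approximation of sub-Riemannian geometry~\cite{Bellaiche}. The formulas~\eqref{eq:U} were suggested by the stopping rules of Root~\cite{Root} and Rost~\cite{Rost}, although the proof does not use them.

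Our sign convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. We write $f\lesssim g$ if $f\leq Cg$ with $C$ depending only on $n$.

\section{Uniform estimates for geodesic trees}

Let $\BB_r\subset\RR^n$ be the closed ball of radius $r$ about $0$. A connection on $\BB_3$ is a smooth field $\Gamma$ of symmetric bilinear maps, and its geodesics solve $\ddot c+\Gamma_c(\dot c,\dot c)=0$. We call $\Gamma$ \emph{small} if $\|\Gamma\|_{C^4}\leq\eta$. The constant $\eta=\eta(n)$ will be decreased finitely many times.

A geodesic from $x$ to $y$ is a solution of
\[
c(t)=(1-t)x+ty+t(1-t)\int_0^1r\bigl[t\,q(tr)+(1-t)\,q(1-r+tr)\bigr]\,dr,
\qquad q=\Gamma_c(\dot c,\dot c).
\]
For small $\Gamma$ and $x,y\in\BB_2$, the contraction principle gives a unique solution $m(x,y,t)$ that is $C^1$-close to the straight segment. It depends smoothly on the data. Since $\dot c$ vanishes when $x=y$, it equals a smooth matrix applied to $h=y-x$. Therefore
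\begin{equation}
\label{eq:m}
m(x,y,t)=(1-t)x+ty+t(1-t)\,B_{x,y,t}(h,h),\qquad\|B\|_{C^2}\lesssim\eta,
\end{equation}
with $B_{x,y,t}$ symmetric and bilinear. For two small connections, $\|B-B'\|_{C^2}\lesssim\|\Gamma-\Gamma'\|_{C^4}$.

The \emph{hull} of $A\subset\BB_2$ is the smallest set that contains $A$ and is closed under $m$. In the charts of $M$ used below, the curves $m$ are shorter than the injectivity radius, so this hull is $\conv A$.

Give $\{0,1\}^N$ a probability measure that charges every point. A \emph{node} of level $k$ is a word of length $k$, and a \emph{process} $V$ is a vector-valued function on the nodes. Its value at level $k$ is a random variable $V_k$. Let $\EE_k$ denote expectation given the first $k$ letters. At a node of level $k<N$, let $V^0,V^1$ be the values at its children, and let $t$ be the conditional probability of child $1$. Put
\[
\delta V_k=\sqrt{t(1-t)}\,(V^1-V^0),\qquad DV_k=V_k-\EE_kV_{k+1},\qquad
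\|V\|_*=\max|V_N|+\max_{\text{nodes}}\EE_k\sum_{i\geq k}|DV_i| .
\]
A \emph{geodesic tree} is a process $X$ with $X_k=m(X^0,X^1,t)$ at each such node; equivalently,
\begin{equation}
\label{eq:tree}
DX_k=B_{X^0,X^1,t}(\delta X_k,\delta X_k).
\end{equation}
It is determined by the measure and by its \emph{leaves} $X_N$. The hull of $A$ is exactly the set of \emph{roots} $X_0$ of trees with leaves in $A$. The point of this section is that its estimates do not depend on $N$.

\begin{lemma}
\label{lem:bmo}
Every process satisfies $|V_k|\leq\|V\|_*$ and $\EE_k\sum_{i\geq k}|\delta V_i|^2\leq2\|V\|_*^2$. A geodesic tree with leaves in $\BB_r$, $r\leq2$, stays in $\BB_r$ and satisfies $\EE_k\sum_{i\geq k}|\delta X_i|^2\leq8$.
\end{lemma}

\begin{proof}
The first bound follows from $V_k=\EE_k(V_N+\sum_{i\geq k}DV_i)$. For the second, sum the inequalities
\[
\EE_k|V_{k+1}|^2=|V_k-DV_k|^2+|\delta V_k|^2\geq|V_k|^2-2|V_k||DV_k|+|\delta V_k|^2 .
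\]
For a tree, \eqref{eq:tree} turns this into $\EE_k|X_{k+1}|^2\geq|X_k|^2+\frac12|\delta X_k|^2$. Backward induction gives both remaining claims.
\end{proof}

\begin{lemma}
\label{lem:stable}
The Hausdorff distance between the hulls of a set $A\subset\BB_2$ for two small connections is $\lesssim\|\Gamma-\Gamma'\|_{C^4}$.
\end{lemma}

\begin{proof}
Let $X,X'$ be trees for $\Gamma,\Gamma'$ with the same leaves and measure, and put $V=X-X'$. Then $V_N=0$, and \eqref{eq:tree} gives
\[
|DV|\lesssim\bigl(\|\Gamma-\Gamma'\|_{C^4}+\eta\|V\|_*\bigr)|\delta X|^2+\eta\,|\delta V|\bigl(|\delta X|+|\delta X'|\bigr).
\]
By Lemma~\ref{lem:bmo} and Cauchy--Schwarz, $\|V\|_*\lesssim\|\Gamma-\Gamma'\|_{C^4}+\eta\|V\|_*$. The last term is absorbed.
\end{proof}

\begin{lemma}
\label{lem:vary}
Let the leaves of a geodesic tree move along $C^{1,1}$ curves $X_N(\lambda)\in\BB_2$, $|\lambda|\leq1$, with $|\dot X_N|,|\ddot X_N|\leq1$. Let the measure be multiplied by $e^{\lambda\chi}$ and normalized, where $\chi:\{0,1\}^N\to\{\pm1\}$. Then the root satisfies $|\dot X_0|,|\ddot X_0|\lesssim1$.
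\end{lemma}

\begin{proof}
Fix $\lambda$ at which all leaves are twice differentiable, and use the measure belonging to this $\lambda$. The process $\chi_k=\EE_k\chi$ has $\|\chi\|_*=1$. Direct differentiation gives
\begin{equation}
\label{eq:tdot}
\dot t=t(1-t)(\chi^1-\chi^0),\qquad\dot\chi_k=1-\chi_k^2,\qquad|\ddot t|\leq4t(1-t)|\chi^1-\chi^0| .
\end{equation}
Put $V=\dot X$ and $W=\ddot X$. Differentiating \eqref{eq:m} at a node yields
\[
|DV|\lesssim|\delta\chi||\delta X|+\eta\bigl(\|V\|_*|\delta X|^2+|\delta V||\delta X|\bigr).
\]
By Lemma~\ref{lem:bmo}, $\|V\|_*\lesssim1+\eta\|V\|_*$, so $\|V\|_*\lesssim1$.

Differentiate again. The terms of $DW$ containing $W$ have the same form as those containing $V$ above. By \eqref{eq:tdot}, every other term is bounded by a constant times $t(1-t)$ times two factors taken from $|X^1-X^0|$, $|V^1-V^0|$, $|\chi^1-\chi^0|$. Hence
\[
|DW|\lesssim|\delta X|^2+|\delta V|^2+|\delta\chi|^2+\eta\bigl(\|W\|_*|\delta X|^2+|\delta W||\delta X|\bigr),
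\]
and $\|W\|_*\lesssim1$ follows in the same way.
\end{proof}

\section{The hull of three points in a model on $\RR^3$}

In this section, geodesics in $\RR^3$ are the solutions of
\begin{equation}
\label{eq:model}
\ddot x=\ddot y=0,\qquad\ddot u=-y\,\dot x^2 .
\end{equation}
Any two points are joined by exactly one of them. Let $a,b\geq0$ and $a+b>0$, and define $\Delta$ and $U^\pm$ as in the introduction.

\begin{prop}
\label{prop:model}
The closed convex hull of $(-a,0,0)$, $(0,1,0)$, $(b,0,0)$ is
\[
K=\{(x,y,u):\ (x,y)\in\Delta,\ U^-(x,y)\leq u\leq U^+(x,y)\}.
\]
Its volume is $(a+b)(2a^2+3ab+2b^2)/180$.
\end{prop}

\begin{proof}
\emph{Boundary values.} Since $\varphi$ is concave and nonnegative, $0\leq w^\pm\leq\varphi$. Comparison with time translates gives $w^\pm_s\leq0$. By the strong maximum principle, $w^\pm_s<0$ for $s>0$, away from the points where $w^\pm$ is held at zero. Both solutions decay exponentially, so $U^\pm$ are continuous on $\Delta$.

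The functions $g^\pm=\int_0^\infty w^\pm ds$ solve $g''=-\varphi$ with the respective zero conditions. Thus
\begin{equation}
\label{eq:green}
g^-=\frac{l^2}{6}(\varphi-\varphi^3),\qquad g^+=g^-+\frac{ab}{3}\varphi,
\end{equation}
where $l=a$ for $x<0$ and $l=b$ for $x>0$. Indeed, if $ab>0$, the slopes of $g^-$ and $\varphi$ jump at $0$ by $(a+b)/3$ and $-(a+b)/(ab)$. If $ab=0$, then $w^+=w^-$. It follows that $U^+=U^-=g^-$ on $\{y=\varphi\}$. Both functions vanish on $\{y=0\}$, and on the side $\{x=0\}$ if $ab=0$. Hence $U^+=U^-$ on $\partial\Delta$, with value zero at the vertices.

\emph{Convexity of $K$.} Put $f^+=w^+$ and $f^-=\varphi-w^-$. Consider an interior point of $\Delta$, with $x\neq0$ in the case of $U^-$. The equation $y=f^\pm(x,s)$ has a unique solution $s=s(x,y)>0$, which is smooth. We have
\[
U^+=sy-F^+(x,s)-\frac{ab}3y,\qquad U^-=sy-F^-(x,s),\qquad
F^+=-\int_s^\infty f^+,\quad F^-=\int_0^sf^- .
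\]
In both cases $F_s=F_{xx}=f$. Since $F_s=y$, the differential of $sy-F$ is $s\,dy-F_x\,dx$. Differentiating again and using $dy=f_x\,dx+f_s\,ds$, we obtain
\begin{equation}
\label{eq:hessian}
\operatorname{Hess}U^\pm=-y\,dx^2+f^\pm_s\,ds^2,\qquad f_s^+<0<f_s^- .
\end{equation}
Consequently, along a geodesic over the interior of $\Delta$, the function $U^+-u$ is concave, and $U^--u$ is convex where $x\neq0$. The function $U^-$ is nonnegative and vanishes on $\{x=0\}$. Hence $U^--u$ remains convex across this line and is affine along it. By continuity the same holds over all of $\Delta$. Thus $K$ is convex and contains the closed hull $H$.

\emph{Minimality of $K$.} The set $H$ is compact and projects onto $\Delta$. Lines parallel to the $u$-axis are geodesics, so its fibers are intervals $[h^-,h^+]$. Two geodesics over the same segment differ by an affine function. Convexity of $H$ therefore makes $h^+-u$ concave and $h^--u$ convex along all geodesics over $\Delta$. In particular $h^+$ is concave and $h^-+x^2$ is convex, so $h^\pm$ are continuous in the interior. Since $U^-\leq h^-\leq h^+\leq U^+$, they are continuous on $\Delta$ and equal $U^\pm$ on $\partial\Delta$.

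Suppose $U^+-h^+$ is positive somewhere. For small $c>0$, the function $U^+-h^++c(x^2+y^2)$ has an interior maximum. Take a geodesic over a line through this point in a direction with $ds=0$, and write the function as
\[
(U^+-u)+(u-h^+)+c(x^2+y^2).
\]
By \eqref{eq:hessian}, the first term has zero second derivative at the point. The second term is convex, and the third has positive second derivative. Small symmetric second differences are therefore positive, which is impossible at a maximum. The same argument applies to $h^--U^-$, using the line $\{x=0\}$ if the maximum lies on it. Hence $H=K$.

\emph{The volume.} In $L^2(-a,b)$ we have $\|w^\pm(\cdot,s)\|^2=\langle\varphi,w^\pm(\cdot,2s)\rangle$, so $\int_0^\infty\|w^\pm\|^2ds=\frac12\langle\varphi,g^\pm\rangle$. Integrating \eqref{eq:U} first in $y$ gives
\[
\iint_\Delta U^+=\frac34\langle\varphi,g^+\rangle-\frac{ab}6\|\varphi\|^2,\qquad
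\iint_\Delta U^-=\frac14\langle\varphi,g^-\rangle .
\]
By \eqref{eq:green}, the difference equals
\[
\frac12\langle\varphi,g^-\rangle+\frac{ab}{12}\|\varphi\|^2=\frac{a^3+b^3}{90}+\frac{ab(a+b)}{36}
=\frac{(a+b)(2a^2+3ab+2b^2)}{180}.\qedhere
\]
\end{proof}

\section{Weighted blow-up}

Consider any filtration $0=F_0\subset F_1\subset\cdots$ with $F_j=T_pM$ for large $j$. A multilinear map is \emph{filtered} if it sends $F_{j_1}\times\cdots\times F_{j_l}$ into $F_{j_1+\cdots+j_l}$. The filtration is \emph{admissible} if all the tensors $\nabla^kR$ at $p$ are filtered. Define $E_j$, $\Lambda_\epsilon$ and $d$ as for Theorem~\ref{thm:box}. Let $\Gamma$ be the Levi-Civita connection in normal coordinates at $p$, and put
\[
\Gamma^\epsilon_x(u,v)=\Lambda_\epsilon^{-1}\Gamma_{\Lambda_\epsilon x}(\Lambda_\epsilon u,\Lambda_\epsilon v).
\]
For a nonempty compact set $A\subset F_1$, let $\CC_\epsilon$ be the closed convex hull of $\exp_p(\epsilon A)$, and put $C_\epsilon=\Lambda_\epsilon^{-1}\exp_p^{-1}\CC_\epsilon$.

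\begin{prop}
\label{prop:blowup}
Suppose the filtration is admissible.
\begin{enumerate}
\item On bounded sets, $\Gamma^\epsilon=\widehat\Gamma+O(\epsilon)$ in every $C^k$ norm. Here $\widehat\Gamma$ is a polynomial connection on $T_pM$ whose exponential maps are polynomial diffeomorphisms.
\item The closed $\widehat\Gamma$-convex hull $\widehat C$ of $A$ is compact, and its Hausdorff distance from $C_\epsilon$ is $O(\epsilon)$.
\item Either $\widehat C$ lies in a $\widehat\Gamma$-totally geodesic submanifold of positive codimension, or $\widehat C$ and all $C_\epsilon$ with small $\epsilon$ contain a common ball.
\item $\vol\CC_\epsilon=(\vol\widehat C+o(1))\,\epsilon^d$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The limit connection.} Trivialize $TM$ by parallel transport along radial geodesics. In this trivialization let $\theta_x$ be the differential of $\exp_p$ at $x$, let $\omega_x$ be the connection form, and let $R_x$ be the curvature. The Taylor series of $R_x$ is $\sum_k\frac1{k!}\nabla^k_{x,\ldots,x}R$. The field $J(t)=t\,\theta_{tx}u$ satisfies
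\[
\ddot J+R_{tx}(J,x)x=0,\qquad J(0)=0,\quad\dot J(0)=u,
\]
and
\[
\omega_x(u)=\int_0^1R_{tx}(x,J(t))\,dt,\qquad
\theta_x\Gamma_x(u,v)=(\partial_u\theta)_xv+\omega_x(u)\theta_xv .
\]
Solving these equations in power series shows that each Taylor coefficient of $\Gamma$, viewed as a multilinear map, is a linear combination of compositions of the tensors $\nabla^kR$. Hence it is filtered. The first terms are $\theta_xu=u-\frac16R(u,x)x+\cdots$ and $\omega_x(u)=\frac12R(x,u)+\cdots$, so
\begin{equation}
\label{eq:gamma}
\Gamma_x(u,u)=\tfrac23R(x,u)u+O(|x|^2|u|^2).
\end{equation}

Give weight $j$ to the coordinates on $E_j$. Every monomial in $(x,u,v)$ in the $E_j$-component of the Taylor series then has weight at least $j$. Taylor's formula gives the stated convergence, with $\widehat\Gamma$ retaining the monomials of weight exactly $j$. These involve only coordinates of weight less than $j$. The geodesic equation is therefore triangular: the $E_j$-component of $\widehat\exp_x(u)$ is $x_j+u_j$ plus a polynomial in lower components. This proves (1).

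\emph{Convergence of the hulls.} The maps $\Lambda_\lambda$ preserve $\widehat\Gamma$. Replacing $A$ by $\lambda A$ replaces $\widehat C$ by $\Lambda_\lambda\widehat C$ and $C_\epsilon$ by $\Lambda_\lambda C_{\lambda\epsilon}$. So we may take $A$ in an arbitrarily small ball about $0$. After a homothety of the coordinates, $A\subset\BB_1$, and $\widehat\Gamma$ and $\Gamma^\epsilon$ are small. Since $C_\epsilon$ is the closed $\Gamma^\epsilon$-hull of $A$, Lemmas~\ref{lem:bmo} and~\ref{lem:stable} give (2). Write $\widehat m$ and $m_\epsilon$ for the maps~\eqref{eq:m}; then $m_\epsilon\to\widehat m$ in $C^2$.

\emph{The interior.} We adapt an argument of Cheeger and Gromoll~\cite[Theorem~1.6]{CG}. Let $\Sigma\subset\widehat C$ be a smooth submanifold of maximal dimension, and let $x\in\Sigma$, $y\in\widehat C$. If $\widehat\exp_x^{-1}y\notin T_x\Sigma$, then $(x',t)\mapsto\widehat m(x',y,t)$ is an immersion on $\Sigma\times(0,1)$ near $(x,t)$ for small $t>0$. This contradicts maximality. Thus $\widehat C$ lies in the connected analytic submanifold $\Sigma_x=\widehat\exp_x(T_x\Sigma)$, and $\Sigma$ is open in $\Sigma_x$. The second fundamental form of $\Sigma_x$ vanishes at $x$. Since $x$ is arbitrary, $\Sigma$ is totally geodesic, and by analyticity so is $\Sigma_x$.

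If $\dim\Sigma<n$, the first alternative in (3) holds. Otherwise $\widehat C$ contains the vertices $y_0,\ldots,y_n$ of an arbitrarily small regular simplex. After rescaling, the map
\[
(t_1,\ldots,t_n)\longmapsto\widehat m(\cdots\widehat m(\widehat m(y_0,y_1,t_1),y_2,t_2)\cdots,y_n,t_n)
\]
is $C^1$-close to its Euclidean counterpart, so it has invertible differential at $(\frac12,\ldots,\frac12)$. It is the $C^1$ limit of the analogous maps built from $m_\epsilon$ and points of $C_\epsilon$. By the inverse function theorem, all their images contain a fixed ball $O$ when $\epsilon$ is small. This proves (3).

\emph{The volume.} The Jacobian of $\exp_p\circ\Lambda_\epsilon$ is $(1+o(1))\epsilon^d$ on bounded sets, so it suffices to show $\vol C_\epsilon\to\vol\widehat C$. By (2), $\limsup\vol C_\epsilon\leq\vol\widehat C$. This settles the first alternative in (3).

In the second, let $o$ be the center of $O$ and fix $t\in(0,1)$. For $y\in\widehat C$ choose a nearest point $y_\epsilon\in C_\epsilon$. The maps $m_\epsilon(y_\epsilon,\cdot,t):O\to C_\epsilon$ converge in $C^1$ to $\widehat m(y,\cdot,t)$, uniformly in $y$. By \eqref{eq:m}, the limit has differential $t(\operatorname{Id}+O(\eta))$. Hence $C_\epsilon\supset\widehat m(\widehat C,o,t)$ for small $\epsilon$. As $t\to0$, the map $\widehat m(\cdot,o,t)$ tends to the identity in $C^1$. Therefore $\liminf\vol C_\epsilon\geq\vol\widehat C$.
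\end{proof}

\section{Proof of Theorem~\ref{thm:three}}

\begin{proof}
The filtration $F_1=F_2=\sigma$, $F_3=T_pM$ is admissible, because each $\nabla^kR$ has at least three arguments. Apply Proposition~\ref{prop:blowup} to $A=\{0,v_1,v_2\}$. This gives the convergence and the volume asymptotics, with $d=2+3(n-2)$. By \eqref{eq:gamma}, the geodesics $\xi+z\in\sigma\oplus\sigma^\perp$ of $\widehat\Gamma$ solve
\begin{equation}
\label{eq:limit}
\ddot\xi=0,\qquad\ddot z=-\tfrac23\bigl(R(\xi,\dot\xi)\dot\xi\bigr)^\perp=-\tfrac23\det(\xi,\dot\xi)\,\mathcal N\dot\xi .
\end{equation}
Thus $\widehat C$ projects onto $\Delta$. Straight lines with constant $\xi$ are geodesics, so the fibers $K_\xi$ are convex.

Fix $\nu\in\sigma^\perp$ and put $\zeta=\langle z,\nu\rangle$. Then $\ddot\zeta=\frac23\det(\xi,\dot\xi)\,\ell(\dot\xi)$. If $\ell=0$, then $\zeta$ is affine along geodesics and vanishes on $\widehat C$. Otherwise,
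\[
\frac{\ddot\zeta}{\mu}=\frac23\,\ell(\xi)\,\dot x\dot y-\frac23(y-y_0)\dot x^2,\qquad
\frac{d^2}{dt^2}P(\xi)=\frac23\,\ell(\xi)\,\dot x\dot y+\frac13(y+2y_0)\dot x^2 .
\]
Hence $u=\zeta/\mu-P$ satisfies $\ddot u=-y\dot x^2$. The map $\xi+z\mapsto(x,y,u)$ takes geodesics to geodesics of~\eqref{eq:model}, and it takes $A$ to the three points of Proposition~\ref{prop:model}. Geodesics are determined by their endpoints in both spaces, and $\widehat C$ is compact. So this map takes $\widehat C$ onto $K$, which is the assertion.
\end{proof}

\section{Proof of Theorem~\ref{thm:box}}

\begin{proof}
In the first case the filtration is admissible by construction. By Proposition~\ref{prop:blowup}, it suffices to show that any $\widehat\Gamma$-totally geodesic submanifold $\Sigma\supset\widehat C$ has dimension $n$.

Straight lines through $0$ are geodesics of every $\Gamma^\epsilon$, and hence of $\widehat\Gamma$. Since $0\in A$, it follows that $E_1\subset T_0\Sigma$. The space $T_0\Sigma$ is closed under the covariant derivatives $\widehat\nabla^k\widehat R$ of the curvature of $\widehat\Gamma$. For $u_i\in E_{j_i}$ and $j=\sum j_i$, smooth convergence of the connections gives
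\[
(\widehat\nabla^k\widehat R)_0(u_1,\ldots,u_{k+3})=\lim_{\epsilon\to0}\epsilon^j\Lambda_\epsilon^{-1}(\nabla^kR)_p(u_1,\ldots,u_{k+3}).
\]
The limit is the $E_j$-component of $(\nabla^kR)_p(u_1,\ldots,u_{k+3})$. By the definition of $F_j$, these components span $E_j$ for $j\geq2$. Induction on $j$ gives $E_j\subset T_0\Sigma$ for all $j$, as required.

In the second case, fix $k\geq2$ and replace $F_j$ by $T_pM$ for all $j\geq k$. The new filtration is admissible and has $E_k\neq0$, so $d\geq k$. Proposition~\ref{prop:blowup}(4) gives $\vol\CC_\epsilon=O(\epsilon^k)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:disc}}

\begin{proof}
For $x\in\CC$, let $\mathcal V(x)$ be the set of velocities $\dot c(0)$ of $C^{1,1}$ curves $c:[-1,1]\to\CC$ with $c(0)=x$, $|\dot c|\leq1$ and $|\nabla_{\dot c}\dot c|\leq1$. By Arzel\`a--Ascoli, the union of these sets is closed in $TM$.

Call a unit vector $e$ at $p\in\CC$ \emph{thin} if there are $x_j\to p$ in $\CC$ such that all accumulation points of vectors $v_j\in\mathcal V(x_j)$ are parallel to $e$. In a chart, with $\pi$ the orthogonal projection onto $e^\perp$, this means
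\begin{equation}
\label{eq:thin}
\max_{v\in\mathcal V(x_j)}|\pi v|\longrightarrow0 .
\end{equation}
The maximum is upper semicontinuous in the base point, so we may take $x_j\in\conv Q$. A diagonal argument shows that the thin vectors form a closed set. We will prove the following.

\medskip
\noindent\textbf{Claim.} \emph{Let $e$ be thin at $p\notin Q$, and put $\gamma(r)=\exp_p(re)$. For all small $r>0$, the point $\gamma(r)$ lies in $\CC$ and $\dot\gamma(r)$ is thin.}
\medskip

\emph{The Claim implies the theorem.} The Claim applies also to $-e$. Together with closedness, it shows that the geodesic tangent to a thin vector stays in $\CC$, in each direction, until it meets $Q$ or forever. Hence there is no thin vector at a point $p\notin\mathcal S$.

It follows that, for some $c>0$, every $x\in\CC$ near $p$ has $v,v'\in\mathcal V(x)$ with $|v\wedge v'|\geq c$. Otherwise choose $x_j\to p$ along which all these wedge products tend to zero, and let $v_j$ be a longest vector in $\mathcal V(x_j)$. Every $v\in\mathcal V(x_j)$ satisfies $\operatorname{dist}(v,\RR v_j)^2\leq|v\wedge v_j|$. A limit of lines containing $v_j$ would then be spanned by a thin vector.

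Let $c_1,c_2$ be curves realizing $v,v'$. For a small fixed $\lambda>0$, let $f(s_1,s_2)$ be the midpoint of $c_1(\lambda s_1)$ and $c_2(\lambda s_2)$. The midpoint map is smooth near $(p,p)$ and preserves $\CC$. Also $df_0=\frac\lambda2(v,v')$, so $f$ has the required properties. The image of $df_0$ lies in the tangent cone of $\CC$, so the rank is at least two.

\emph{Localization.} We turn to the Claim. Use normal coordinates at $p$, scaled so that the ball of radius $r$ becomes $\BB_1$. We write $e$ also for the coordinate unit vector along $\gamma$, so that $\gamma(r)$ is the point $e$. For small $r$, the connection is small, and $\BB_1$ is convex and disjoint from $Q$.

Put $H=\conv Q$ and $H'=\conv(H\cap\partial\BB_1)$. The set $(H\setminus\BB_1)\cup H'$ is convex. Indeed, a minimizing geodesic between two of its points lies in $H$, and each of its maximal subarcs in $\BB_1$ has endpoints in $H'$. Since this set contains $Q$, we get $H\cap\BB_1=H'$.

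Thus, for large $j$, the point $x_j$ in~\eqref{eq:thin} is the root of a geodesic tree $X$ with leaves in $\CC\cap\partial\BB_1$. We omit $j$ from the notation for this tree.

\emph{The first variation of the root.} Write $\beta(x,y,t)=B_{x,y,t}(h,h)$, where $h=y-x$. At each node, evaluate at $(x,y)=(X^0,X^1)$ and assign to its children the matrices
\[
L^0=\frac{\partial_xm}{1-t}=\operatorname{Id}+t\,\partial_x\beta,\qquad
L^1=\frac{\partial_ym}{t}=\operatorname{Id}+(1-t)\,\partial_y\beta .
\]
Define processes $\Theta$ and $Y$ by
\[
\Theta_0=\operatorname{Id},\quad\Theta_{k+1}=\Theta_kL_{k+1},\qquad
Y_0=0,\quad DY_k=0,\quad\delta Y_k=\sqrt{t(1-t)}\,\Theta_k\,\partial_tm .
\]
For a variation as in Lemma~\ref{lem:vary}, we have $\dot X_k=\EE_k(L_{k+1}\dot X_{k+1})+\dot t\,\partial_tm$ at $\lambda=0$. Multiplying by $\Theta_k$, using \eqref{eq:tdot}, and summing, we obtain
\begin{equation}
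\label{eq:variation}
\dot X_0=\EE(\Theta_N\dot X_N)+\EE\sum_k\delta\chi_k\,\delta Y_k=\EE\bigl(\Theta_N\dot X_N+\chi Y_N\bigr).
\end{equation}
If the leaves move in $\CC$, so does the root. Lemma~\ref{lem:vary} then puts a positive multiple of $\dot X_0$, with factor independent of $j$, in $\mathcal V(x_j)$. By \eqref{eq:thin},
\begin{equation}
\label{eq:null}
\pi\dot X_0\longrightarrow0\quad\text{as $j\to\infty$, uniformly over all such variations.}
\end{equation}
Both \eqref{eq:variation} and \eqref{eq:null} hold for any tree in $\CC\cap\BB_1$ with root $x_j$.

\emph{Stopping.} Let $K_0$ be a large constant. Stop each branch at the first node where
\[
\sum_{i<k}|\delta X_i|^2>K_0,\qquad|Y_k|>K_0,\qquad\text{or}\qquad|\Theta_k-\operatorname{Id}|>\tfrac14,
\]
by assigning its point to all its descendants. This gives a geodesic tree in $\CC\cap\BB_1$ with the same root, and from now on $X,\Theta,Y$ refer to it. All three processes are constant after stopping. Since $|L-\operatorname{Id}|\lesssim\eta$, we have $|\Theta-\operatorname{Id}|\leq\frac12$ everywhere.

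The bounds $|\partial_x\beta|+|\partial_y\beta|\lesssim\eta|h|$ and $|\partial_x\beta+\partial_y\beta|\lesssim\eta|h|^2$ give
\[
|\delta\Theta|\lesssim\eta|\delta X|,\qquad|D\Theta|\lesssim\eta|\delta X|^2 .
\]
Also $|\delta Y|\lesssim|\delta X|$. By Lemma~\ref{lem:bmo}, with constants independent of $K_0$,
\[
\EE\sum_k|\delta X_k|^2\lesssim1,\qquad\EE|Y_N|^2\lesssim1,\qquad\EE|\Theta_N-\operatorname{Id}|\lesssim\eta .
\]
Fix $K_0=K_0(n)$ and decrease $\eta$ so that stopping has probability at most $\frac1{10}$. Then $X_N\in\partial\BB_1$ with probability at least $\frac9{10}$. Single steps are bounded, so on every branch
\begin{equation}
\label{eq:stopped}
\sum_k|\delta X_k|^2\lesssim1,\qquad|Y_N|\lesssim1 .
\end{equation}
Keep the leaves fixed, and let $\chi$ be the sign of a coordinate of $\pi Y_N$, with value $1$ where that coordinate vanishes. Equations~\eqref{eq:variation} and~\eqref{eq:null} give $\EE|\pi Y_N|\to0$. By \eqref{eq:stopped}, $\|\pi Y_N\|_2\to0$, where $\|\cdot\|_2$ is the $L^2$ norm.

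\emph{The tree concentrates on $\gamma$.} The axis $\RR e$ is a linearly parametrized geodesic, so $B_{x,y,t}(e,e)=0$ for $x,y$ on it. Hence $B_{x,y,t}(e,e)$, its derivative in $t$, and its derivatives in $x$ and $y$ along $e$ are all $\lesssim\eta(|\pi x|+|\pi y|)$. Put $\varrho=(|\pi x|+|\pi y|)|h|+|\pi h|$. Splitting $h$ into its axial and transverse parts gives
\begin{equation}
\label{eq:axis}
|\beta|+|\partial_t\beta|+|(\partial_x\beta+\partial_y\beta)e|\lesssim\eta\varrho|h|,\qquad
|(\partial_x\beta)e|+|(\partial_y\beta)e|\lesssim\eta\varrho .
\end{equation}
Since $|\pi x|,|\pi y|\leq|\pi m|+|\pi h|+|\beta|$, we also have $\varrho\lesssim|\pi m||h|+|\pi h|$. Define
\[
Z_k=\pi X_k,\qquad T_k=\Theta_ke-e,\qquad\rho_k=|Z_k||\delta X_k|+|\delta Z_k| .
\]
Then $\sqrt{t(1-t)}\,\varrho\lesssim\rho_k$ at each node, and \eqref{eq:axis} yields
\begin{equation}
\label{eq:system}
|DZ_k|+|DT_k|\lesssim\eta\rho_k|\delta X_k|,\qquad|\delta T_k|\lesssim\eta\rho_k,\qquad
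|\delta Z_k|\lesssim|\pi\,\delta Y_k|+|T_k||\delta X_k|+\eta\rho_k .
\end{equation}
For the last bound we used $|\partial_tm-h|\lesssim\eta\varrho$, the identity $\pi\Theta_kh=\langle h,e\rangle\pi T_k+\pi\Theta_k\pi h$, and $|\pi\Theta_k\pi h|\geq\frac12|\pi h|$.

Write $[\rho]=(\EE\sum_k|\rho_k|^2)^{1/2}$, and likewise for other sequences. For any process $V$, Doob's inequality gives
\[
\bigl\|\max_k|V_k|\bigr\|_2\leq|V_0|+\Bigl\|\sum_k|DV_k|\Bigr\|_2+2[\delta V].
\]
Combining this with \eqref{eq:stopped}, \eqref{eq:system} and Cauchy--Schwarz, we obtain in turn
\[
\bigl\|\max_k|T_k|\bigr\|_2\lesssim\eta[\rho],\qquad
[\delta Z]\lesssim\|\pi Y_N\|_2+\eta[\rho],\qquad
\bigl\|\max_k|Z_k|\bigr\|_2\lesssim|x_j|+\|\pi Y_N\|_2+\eta[\rho].
\]
By \eqref{eq:stopped} again, $[\rho]\lesssim|x_j|+\|\pi Y_N\|_2+\eta[\rho]$. Absorbing the last term gives $[\rho]\to0$. Therefore
\begin{equation}
\label{eq:concentration}
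\|\pi X_N\|_2\longrightarrow0,\qquad\|T_N\|_2\longrightarrow0 .
\end{equation}

Let $\Omega_\pm$ be the events that $X_N$ lies on the unit hemisphere centered at $\pm e$, with the equator counted in $\Omega_+$. Their probabilities sum to at least $\frac9{10}$. By \eqref{eq:concentration}, $(X_N\mp e)\mathbf 1_{\Omega_\pm}\to0$ in $L^2$. By \eqref{eq:tree} and Lemma~\ref{lem:bmo}, $|\EE X_N-x_j|\lesssim\eta$. So the two probabilities differ by at most $\frac1{10}+O(\eta)+o(1)$. Hence every neighborhood of the point $e$ contains $X_N$ with probability at least $\frac13$ for large $j$. In particular, $\gamma(r)\in\CC$.

\emph{Thinness propagates.} Suppose $\dot\gamma(r)$ is not thin. Then every point of $\CC$ in some neighborhood of $\gamma(r)$ is the center of a curve in $\CC$ whose velocity $v$ has $|\pi v|\geq c>0$. After a fixed linear reparametrization and a decrease of $c$, these curves satisfy the bounds of Lemma~\ref{lem:vary}. Move the leaves in this neighborhood along them, fix the other leaves, and take $\chi\equiv1$.

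At a moving leaf, $|\pi\Theta_N\dot X_N|\geq c/2-|T_N|$. By \eqref{eq:concentration}, some coordinate of $\pi\Theta_N\dot X_N$ has $L^1$ norm at least $c/(6n)-o(1)$. Reverse the curves at the leaves where this coordinate is negative. Since $\EE Y_N=0$, equation~\eqref{eq:variation} gives $|\pi\dot X_0|\geq c/(6n)-o(1)$. This contradicts~\eqref{eq:null} and proves the Claim.
\end{proof}

\end{document}
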